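\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sE}{\mathscr E}
\newcommand{\Et}{\operatorname{Et}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Spec}{\operatorname{Spec}}
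\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}

\title{\'Etale Coordinates and Tubular Neighborhoods\\ for Smooth Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth affine scheme of relative dimension $n$ over a commutative
ring.  We prove that $X\times\A^k$ admits an \'etale morphism to $\A^{n+k}$ for
some $k$ if and only if the cotangent bundle of $X$ is stably trivial.  The
space of all such morphisms is weakly homotopy equivalent to the space of
stable trivializations; over a field, its homotopy groups are the groups
$K_{i+1}(X)$.  Thus algebraic \'etale maps obey a stable homotopy principle,
which the Jacobian conjecture would have ruled out.  It follows that every
smooth closed subvariety of affine space has, after enlarging the ambient
space, an \'etale tubular neighborhood defined on its entire normal bundle.
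We extend the existence theorem to flexible targets and show that every finite
group acts faithfully by birational deck transformations of some Keller map.
Finally, without adding variables, we prove that every \'etale endomorphism of
the complexification of a compact connected Lie group $G$ is finite if and
only if $G$ is a torus.  By a theorem of Long, this Jacobian property is
therefore equivalent to the Mathieu property of $G$.
\end{abstract}

\begin{center}
\begin{minipage}{0.92\textwidth}
\small
\noindent\textit{2020 Mathematics Subject Classification.}
14R15, 14B25, 14R20, 19D25, 22E46
\end{minipage}
\end{center}

\section{Introduction}

Keller asked in \cite{Keller1939} whether a polynomial self-map of affine space
with Jacobian determinant $1$, now called a \emph{Keller map}, must be
invertible.  Mathieu \cite{Mathieu1997} proposed to deduce this Jacobian
conjecture from a conjecture on Haar moments of compact connected Lie groups,
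and Miyanishi \cite{Miyanishi1985} asked, for other varieties, whether \'etale
endomorphisms must be finite.  Each of these questions expresses the
expectation that algebraic \'etale maps are rigid.

That expectation has not survived.  Dubouloz and Palka found nonfinite \'etale
endomorphisms of $\mathbb Q$-acyclic surfaces \cite{DuboulozPalka2018}.  In July
2026 Alp\"oge announced a noninvertible polynomial map of $\C^3$ with constant
nonzero Jacobian \cite{Alpoge2026}; it was explained and generalized in
\cite{Gallagher2026,Gao2026,Tao2026}.  Long \cite{Long2026} then showed that
Mathieu's conjecture holds only for tori, where it is a theorem of Duistermaat
and van der Kallen \cite{DvdK1998}.  These results leave open what does govern
the existence of \'etale maps.

In differential topology the corresponding answer is a homotopy principle:
immersions are controlled by bundle data \cite{Hirsch1959,Gromov1986}.
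Forstneri\v c proved such a principle for holomorphic submersions from a Stein
$n$-fold to $\C^q$ with $q<n$ \cite{Forstneric2003}, and a recent preprint
shows that every parallelizable Stein $n$-fold immerses holomorphically in
$\C^n$ \cite{Equidimensional2026}.  The literal algebraic analogue is false;
see Loeb's examples in \cite[Section~2]{Forstneric2003} and Remark
\ref{rem:haar} below.  The Jacobian conjecture would have excluded even the
stable analogue, in which one may multiply by an affine space (Remark
\ref{rem:quadric}).  We show that the stable analogue is true, over every base
ring.

Let $R$ be a commutative ring and let $X$ be a smooth affine $R$-scheme of
relative dimension $n$.  Put $\Delta^p=\Spec R[t_0,\ldots,t_p]/(\sum t_i-1)$.
Let $\Fr(X)$ be the simplicial set whose $p$-simplices are the ordered bases of
$\Omega_{X\times\Delta^p/\Delta^p}$.  Let $\Et(X)$ be the simplicial set whose
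$p$-simplices are the $n$-tuples of functions on $X\times\Delta^p$ whose
differentials form such a basis.  Its vertices are the \'etale morphisms
$X\to\A^n_R$.  Adjoining a new coordinate, or its differential, defines
\[
 \Et^\infty(X)=\varinjlim_k\Et(X\times\A^k),
 \qquad
 \Fr^\infty(X)=\varinjlim_k\Fr(X\times\A^k).
\]

\begin{theorem}[Classification of \'etale coordinates]\label{thm:classification}
For $X$ and $R$ as above, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for some $k$ there is an \'etale $R$-morphism
$X\times\A^k\to\A^{n+k}_R$;
\item $\Omega_{X/R}$ is stably free.
\end{enumerate}
Moreover, the differential $d:\Et^\infty(X)\to\Fr^\infty(X)$ is a weak homotopy
equivalence.  If $R$ is a field and \textup{(ii)} holds, then the path
components of $\Et^\infty(X)$ form a torsor under $K_1(X)$, and each component
has $\pi_i\simeq K_{i+1}(X)$ for $i\geq1$.
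\end{theorem}

The theorem has a consequence for every smooth affine scheme, whatever its
cotangent bundle.  It is classical that the normal bundle of $X\subseteq\A^m$
has a map to $\A^m$ that is \'etale near the zero section.  After enlarging the
ambient space, the degeneracy locus can be removed altogether.

\begin{theorem}[Algebraic tubular neighborhoods]\label{thm:tubular}
Let $X\subseteq\A^m_R$ be a closed subscheme that is smooth over $R$.  For
some $l$, the total space $\cN$ of the normal bundle of $X=X\times\{0\}$ in
$\A^{m+l}_R$ admits an \'etale morphism
\[
 e:\cN\longrightarrow\A^{m+l}_R
\]
that restricts to the inclusion on the zero section and induces the identity
on normal bundles.  Moreover, the scheme $e^{-1}(X)$ is exactly the zero
section.
\end{theorem}

Affine space can be replaced by other targets.  A smooth complex affine variety
is \emph{flexible} if the vector fields of its $\Ga$-actions span every tangent
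space \cite{AFKKZ2013}.

\begin{theorem}[Flexible targets]\label{thm:flexible}
Let $X$ be a smooth complex affine variety.  Let $Y$ be a flexible smooth affine
variety or a homogeneous space of a connected complex semisimple group.  For a
morphism $f:X\to Y$, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for some $k,l$ there is an \'etale morphism
$X\times\A^k\to Y\times\A^l$ whose $Y$-component equals $f$ on $X\times\{0\}$;
\item $\Omega_X\oplus\cO_X^k\simeq f^*\Omega_Y\oplus\cO_X^l$ for some $k,l$.
\end{enumerate}
\end{theorem}

These theorems produce Keller maps with prescribed features.  A Keller map
whose function field extension is Galois is invertible \cite{Campbell1973}.  In
contrast, every finite group is the Galois group of the top step in some
Keller extension, and the intermediate field need not be stably rational
(Corollary \ref{cor:galois}).

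Our last theorem returns to Mathieu's setting and involves no added variables.
For a compact connected Lie group $G$, the algebra $\cR(G)$ of representative
functions is the coordinate ring of the complexification $G_\C$.  The group has
the \emph{Mathieu property} if, for $f,h\in\cR(G)$, the vanishing of
$\int_Gf^m$ for all $m\geq1$ forces $\int_Ghf^m=0$ for all large $m$.

\begin{theorem}[The Jacobian property for groups]\label{thm:groups}
For a compact connected Lie group $G$, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every \'etale endomorphism of the variety $G_\C$ is finite;
\item $G$ has the Mathieu property;
\item $G$ is a torus.
\end{enumerate}
\end{theorem}

The equivalence of (ii) and (iii) is \cite[Theorem~1.1]{Long2026}.  What we add
is (i).

The argument for Theorem \ref{thm:classification} has three parts.  We modify
Alp\"oge's map so that it is defined over $\Z$ and omits a line; this gives
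\'etale maps from affine space to $SL_r\times\A^1$.  Next, transverse linear
sections of $X$ form a scheme that is \'etale over affine space but has a factor
$GL_r$.  An auxiliary threefold absorbs the determinant, leaving only factors
that the first part parametrizes.  The result is a single polynomial formula,
and applying it in families gives the homotopy statement.  For Theorem
\ref{thm:flexible} we compose generic flows and use the same Keller map to avoid
their critical set.

Several ideas are borrowed.  Describing the counterexample by a simple root of
a polynomial follows \cite{Gallagher2026,Gao2026,Tao2026}.  Passing to the
normal bundle to trivialize differentials is Elkik's device \cite{Elkik1973}.
Composed flows come from \cite{Gromov1989,AFKKZ2013}.  Forstneri\v c
\cite{Forstneric2003} avoids critical sets by precomposing with
Fatou--Bieberbach maps, and Keller maps play that role here.  We use the
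Quillen--Suslin theorem over $\Z$ and $\C$ \cite{Quillen1976} and the basic facts
of $K$-theory in \cite{Weibel2013}.

\section{A Keller map that omits a line}\label{sec:keller}

Let $x,\beta,g$ be indeterminates, and put
\begin{equation}\label{eq:BE}
 B(\beta,g)=1+2\beta-3g\beta^2,
 \qquad
 E(\beta,g)=1+\beta-2g\beta^2,
 \qquad
 T=-\frac{\beta}{x},
 \qquad
 c=xg.
\end{equation}
For $H\in\Z[T,c]$, define $a_H,b_H\in\Z[x^{\pm1},\beta,g]$ by
\begin{equation}\label{eq:root}
 H+b_HT+a_H=0,
 \qquad
 \partial_TH+b_H=\frac1x.
\end{equation}

\begin{lemma}[Simple-root Jacobian]\label{lem:root}
For every $H$,
\begin{equation}\label{eq:root-jacobian}
 da_H\wedge db_H\wedge dc=x^{-3}\,dx\wedge d\beta\wedge dg.
\end{equation}
For $H=cT^3+T^2$ one has $a_H=\beta E/x^2$ and $b_H=B/x$.
\end{lemma}

\begin{proof}
By \eqref{eq:root}, $da_H\equiv-x^{-1}dT$ modulo $db_H,dc$, and
$db_H\equiv-x^{-2}dx$ modulo $dT,dc$.  The left side of
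\eqref{eq:root-jacobian} is therefore $x^{-3}dT\wedge dx\wedge dc$.  Modulo
$dx$ we have $dT\equiv-x^{-1}d\beta$ and $dc\equiv x\,dg$, which proves the
identity.  For $H=cT^3+T^2$, substitute \eqref{eq:BE} in
$b_H=x^{-1}-3cT^2-2T$ and $a_H=2cT^3+T^2-T/x$.
\end{proof}

\begin{proposition}[An integral Keller map]\label{prop:Phi}
There are $a,b,c\in\Z[x,y,z]$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item the map $\Phi=(a,b,c)$ has Jacobian determinant $1$;
\item $b$ and $1-c$ generate the unit ideal;
\item $a,b,c$ generate the ideal $(x,y,z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Substitute
\[
 \beta=1+2xy+x^2(z+1),
 \qquad
 g=1-3xy-x^2(z+1).
\]
Then $\partial(\beta,g)/\partial(y,z)=x^3$, and expansion gives
\[
 B\equiv xy\pmod{x^2},
 \qquad
 E\equiv x^2(16y^2-z-1)\pmod{x^3}.
\]
Take $H=(1-c^2)(cT^3+T^2)$ and write $w=cT=-\beta g$.  The functions $a=a_H$
and $b=b_H$ are
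\[
 a=\frac{\beta E}{x^2}-2w^3-w^2,
 \qquad
 b=\frac Bx+c(3w^2+2w).
\]
They are polynomials, and (i) follows from \eqref{eq:root-jacobian}.  The second
equation of \eqref{eq:root}, multiplied by $x$, reads
\[
 xb+(1-c^2)(1-B)=1,
\]
which gives (ii).

The ideals $(x)$ and $(g)$ are comaximal, so the scheme $c=0$ is the disjoint
union of $x=0$ and $g=0$.  Where $g=a=b=0$, the element $x$ is invertible and
\eqref{eq:root} gives $T^2=0$ and $2T=1/x$; this scheme is empty.  Modulo $x$ we
have $w=-1$, $b=y$, and $a=16y^2-z$.  This proves (iii).
\end{proof}

\begin{corollary}[Parametrization of $SL_r$]\label{cor:SL}
For every $r\geq1$ there is an \'etale morphism
$\A^{r^2}\to SL_r\times\A^1$ over $\Z$.
\end{corollary}

\begin{proof}
The case $r=1$ is trivial.  For $r\geq2$, the first column makes $SL_r$ a torsor
over $\A^r\setminus\{0\}$ under a group that is isomorphic, as a scheme, to
$SL_{r-1}\times\A^{r-1}$.  By Proposition \ref{prop:Phi}, the morphism
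\[
 \A^{r+1}\longrightarrow(\A^r\setminus\{0\})\times\A^1,
 \qquad
 (x,y,z,t_3,\ldots,t_r)\longmapsto\bigl((1-c,b,t_3,\ldots,t_r),\,a\bigr),
\]
is well defined and \'etale.  The pair $(1-c,b)$ is the first column of a matrix
in $SL_2(\Z[x,y,z])$, so the displayed column can be completed to a block
triangular matrix of determinant $1$.  The pullback of the torsor
$SL_r\times\A^1$ is therefore trivial.  We obtain an \'etale morphism
\[
 \A^{2r-1}\times(SL_{r-1}\times\A^1)\longrightarrow SL_r\times\A^1,
\]
and induction completes the proof.
\end{proof}

\section{The universal \'etale formula}\label{sec:formula}

Corollary \ref{cor:SL} cannot hold for $GL_r$, whose determinant is a
nonconstant unit.  The following threefold removes this difficulty.  Let
\[
 Z=\{(P,v)\in M_{2\times2}\times\A^2:\ \operatorname{tr}P=1,\ \det P=0,\ Pv=v\}
\]
over $\Z$, and let $j=(j_1,\ldots,j_6)$ be its embedding in $\A^6$.  Tuples of
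functions and of forms will be treated as columns.

\begin{lemma}[The auxiliary threefold]\label{lem:Z}
The scheme $Z$ is smooth of relative dimension $3$.  The $\Gm$-torsor
$\widetilde Z\to Z$ of generators of $\Omega^3_Z$ is isomorphic, as a scheme,
to $SL_2\times\A^1$.
\end{lemma}

\begin{proof}
The matrix $P$ is an idempotent whose image and kernel are line bundles.
Choosing local bases of these bundles shows that
\[
 SL_2\times\A^1\longrightarrow Z,
 \qquad
 (\sigma,t)\longmapsto
 \bigl(\sigma\diag(1,0)\sigma^{-1},\ \sigma\cdot(t,0)^{\mathsf T}\bigr),
\]
is a torsor for the action
$(\sigma,t)\cdot\lambda=(\sigma\diag(\lambda,\lambda^{-1}),\lambda^{-1}t)$ of
$\Gm$.  Hence $Z$ is smooth of relative dimension $3$.  Let $\omega$ be a
bi-invariant volume form on $SL_2$.  Contracting $\omega\wedge dt$ with the
vector field of the action gives a generator of the pullback of $\Omega^3_Z$,
of weight $-1$.  This generator defines a morphism
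$SL_2\times\A^1\to\widetilde Z$ over $Z$ that is equivariant with respect to
$\lambda\mapsto\lambda^{-1}$.  Such a morphism of torsors is an isomorphism.
\end{proof}

By Corollary \ref{cor:SL} we may fix an \'etale morphism
$\A^4\to\widetilde Z$.  It consists of a morphism $\zeta:\A^4\to Z$ and a
generator $\varpi$ of $\zeta^*\Omega^3_Z$.  The forms $dj_i$ define a surjection
$\cO^6\to\zeta^*\Omega_Z$, whose target and kernel are free by the
Quillen--Suslin theorem.  We may therefore also fix
$V\in GL_6(\Z[u_1,\ldots,u_4])$ such that, in the module $\zeta^*\Omega_Z$,
\begin{equation}\label{eq:V}
 V\,dj=\begin{pmatrix}\eta\\0\end{pmatrix},
 \qquad
 \eta_1\wedge\eta_2\wedge\eta_3=\varpi.
\end{equation}

\begin{definition}
Let $X$ be smooth of relative dimension $n$ over a scheme $S$.  A \emph{framed
map} on $X$ is a pair $\iota\in\cO(X)^m$, $U\in GL_m(\cO(X))$ such that
\[
 U\,d\iota=\begin{pmatrix}\theta\\0\end{pmatrix}
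\]
for some basis $\theta=(\theta_1,\ldots,\theta_n)$ of $\Omega_{X/S}$.
\end{definition}

\begin{theorem}[Universal formula]\label{thm:formula}
Put $N=(n+3)(m+7)$.  Every framed map $(\iota,U)$ determines an \'etale
$S$-morphism
\[
 \sE(\iota,U):X\times\A^{N-n}\longrightarrow\A^N_S.
\]
Its components are polynomials with integer coefficients in the entries of
$\iota$, the entries of $U$, and the $N-n$ new variables.  These polynomials
depend only on $n$ and $m$.
\end{theorem}

\begin{proof}
Put $r=n+3$, $\mu=m+6$, and $\iota'=(\iota,j):X\times Z\to\A^\mu$.  Let
$W\subseteq X\times Z\times M_{r\times\mu}$ be the open subscheme of triples
$(x,z,A)$ for which the $r$ entries of $A\,d\iota'$ form a basis of
$\Omega_{X\times Z/S}$.  The morphism
\begin{equation}\label{eq:incidence}
 W\longrightarrow S\times M_{r\times\mu}\times\A^r=\A^N_S,
 \qquad
 (x,z,A)\longmapsto\bigl(A,\ A\iota'(x,z)\bigr),
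\end{equation}
is \'etale, because $d(A\iota')\equiv A\,d\iota'$ modulo the entries of $dA$.

On $W$, the exterior product of the entries of $A\,d\iota'$ equals
$\theta_1\wedge\cdots\wedge\theta_n\wedge\varpi'$ for a unique generator
$\varpi'$ of the pullback of $\Omega^3_Z$.  This defines a morphism
$W\to\widetilde Z$.  The fiber product $W'=W\times_{\widetilde Z}\A^4$ is
\'etale over $W$.  Its points are the triples $(x,u,A)$ for which that exterior
product, taken at $(x,\zeta(u))$, equals
$\theta_1\wedge\cdots\wedge\theta_n\wedge\varpi(u)$.

Let $\Pi$ be the permutation matrix that reorders $(\theta,0,\eta,0)$ as
$(\theta,\eta,0,0)$.  Given $(x,u)$, every $A$ can be written uniquely as
\begin{equation}\label{eq:A}
 A=(\sigma\mid h)\,\Pi\,\diag\bigl(U(x),V(u)\bigr),
 \qquad
 \sigma\in M_{r\times r},\quad h\in M_{r\times(\mu-r)}.
\end{equation}
Then $A\,d\iota'$ is $\sigma$ times the column $(\theta,\eta)$.  By
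\eqref{eq:V}, the condition defining $W'$ is $\det\sigma=1$.  Thus
\[
 W'\simeq X\times\A^4\times SL_r\times M_{r\times(\mu-r)}.
\]
Apply Corollary \ref{cor:SL} to the factor $SL_r$ together with one entry of
$h$.  This gives an \'etale morphism $X\times\A^{N-n}\to W'$.  Let
$\sE(\iota,U)$ be its composite with $W'\to W\to\A^N_S$.  Formulas
\eqref{eq:incidence} and \eqref{eq:A} show that it has the stated form.
\end{proof}

\begin{corollary}[Existence over any base]\label{cor:existence}
Let $X$ be an affine scheme that is smooth of relative dimension $n$ over a
scheme $S$.  There is an \'etale $S$-morphism $X\times\A^k\to\A^{n+k}_S$ for
some $k$ if and only if $\Omega_{X/S}$ is stably free.
\end{corollary}

\begin{proof}
Such a morphism trivializes $\Omega_{X/S}\oplus\cO_X^k$ along $X\times\{0\}$.
For the converse, multiply $X$ by an affine space so that $\Omega_{X/S}$ has a
basis $\theta$.  Since $X$ is affine, there is a tuple $\iota\in\cO(X)^m$ whose
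differentials define a surjection $\cO_X^m\to\Omega_{X/S}$.  Its kernel $K$
satisfies $K\oplus\cO_X^n\simeq\cO_X^m$.  After we append $n$ zero functions to
$\iota$, the kernel is therefore free.  Let the rows of $U$ be lifts of
$\theta_1,\ldots,\theta_n$, followed by a basis of the kernel.  Then
$(\iota,U)$ is a framed map, and Theorem \ref{thm:formula} applies.
\end{proof}

\section{Homotopies and completion of the classification}

In this section $X$ is smooth and affine of relative dimension $n$ over $R$.  Two
\'etale morphisms to affine space are \emph{homotopic}, written $e\sim e'$, if
they are joined by a finite chain of \'etale morphisms over $R[t]$, evaluated at
$t=0$ and $t=1$.  A construction is \emph{natural} if it commutes with change of
the base ring.

We use Whitehead's lemma in the following form: a block triangular matrix with
diagonal blocks $M$ and $M^{-1}$ is joined to the identity by a natural
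polynomial path of invertible matrices.  Indeed, put
\[
 w(M)=\begin{pmatrix}I&M\\0&I\end{pmatrix}
 \begin{pmatrix}I&0\\-M^{-1}&I\end{pmatrix}
 \begin{pmatrix}I&M\\0&I\end{pmatrix}.
\]
Then $\diag(M,M^{-1})=w(M)w(-I)$.  The given matrix is thus a product of block
unipotent matrices, and we multiply their off-diagonal blocks by $t$.

\begin{lemma}[Integrating a path of frames]\label{lem:path}
Let $e_0,e_1:X\to\A^n_R$ be \'etale, with $de_1=M\,de_0$.  A matrix
$M_t\in GL_n(\cO(X)[t])$ with $M_0=I$ and $M_1=M$ naturally determines a
homotopy $e_0\times\id\sim e_1\times\id$ on $X\times\A^{N-n}$, where
$N=(n+3)(2n+7)$.
\end{lemma}

\begin{proof}
Over $R[t]$, put
\[
 \iota_t=\begin{pmatrix}(1-t)e_0\\te_1\end{pmatrix},
 \qquad
 U_t=\begin{pmatrix}I&2tM\\0&I\end{pmatrix}
 \begin{pmatrix}M_t&0\\0&M_t^{-1}\end{pmatrix}
 \begin{pmatrix}(1+t)I&tM^{-1}\\-tM&(1-t)I\end{pmatrix}.
\]
The last factor has determinant $1$, as conjugation by $\diag(I,M)$ shows, and it
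sends $d\iota_t$ to $(de_0,0)$.  Hence $U_t\,d\iota_t=(M_t\,de_0,0)$, so
$(\iota_t,U_t)$ is a framed map over $R[t]$.  At the endpoints the matrices are
constant:
\[
 U_0=\begin{pmatrix}I&0\\0&I\end{pmatrix},
 \qquad
 U_1=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.
\]
By the last assertions of Theorem \ref{thm:formula}, the \'etale family
$\sE(\iota_t,U_t)$ joins $F_0\circ(e_0\times\id)$ to $F_1\circ(e_1\times\id)$.
Here $F_0,F_1$ are the \'etale endomorphisms of $\A^N_\Z$ obtained in the special
case $X=\A^n_\Z$, $e_0=e_1=\id$, $M_t=I$.

That special case joins $F_0$ to $F_1$ over $\Z[t]$.  Composing it with
$e_1\times\id$ gives
\[
 F_0\circ(e_0\times\id)\sim F_0\circ(e_1\times\id).
\]
The \'etale families $F_0(y)-tF_0(0)$ and $t^{-1}(F_0(ty)-F_0(0))$ join $F_0$ to
its linear part $L\in GL_N(\Z)$.  We may thus replace $F_0$ by $L$ and then
compose with $L^{-1}$.
\end{proof}

\begin{proposition}[Stable normal form]\label{prop:normal-form}
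Let $e_0,e_1:X\to\A^n_R$ be any \'etale morphisms, with $de_1=M\,de_0$.  After
adjoining a number of coordinates that depends only on $n$, the maps
\[
 (x,v)\longmapsto(e_1(x),v),
 \qquad
 (x,v)\longmapsto(e_0(x),M(x)v)
\]
on $X\times\A^n$ are naturally homotopic.
\end{proposition}

\begin{proof}
Write $d(Mv)=M\,dv+C\,de_0$.  Then
\[
 \begin{pmatrix}de_1\\dv\end{pmatrix}
 =\begin{pmatrix}M&0\\-M^{-1}C&M^{-1}\end{pmatrix}
 \begin{pmatrix}de_0\\d(Mv)\end{pmatrix}.
\]
Apply Whitehead's lemma and then Lemma \ref{lem:path}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Corollary \ref{cor:existence} proves that (i) and (ii) are equivalent.  If they
fail, both simplicial sets are empty.  Assume that they hold, and write
$X_k=X\times\A^k$.  Fix an \'etale morphism $e_0$ from some $X_k$ to affine
space, and use the same letter for its stabilizations.  Writing a basis as
$M\,de_0$ identifies $\Fr(X_k)$, for all large $k$, with the simplicial group
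$GL_{n+k}(\cO(X_k\times\Delta^\bullet))$.  Define
\[
 s:\Fr(X_k)\longrightarrow\Et(X_{n+2k}),
 \qquad
 s(M)=(e_0,Mv).
\]
Then
\[
 d\,s(M)=\begin{pmatrix}I&0\\C&M\end{pmatrix}
 =\begin{pmatrix}M&0\\0&I\end{pmatrix}
 \begin{pmatrix}M^{-1}&0\\C&M\end{pmatrix}.
\]
A polynomial homotopy that is natural in $\Delta^p$ induces a simplicial
homotopy, through the standard triangulation of $\Delta^p\times\Delta^1$.  By
Whitehead's lemma, $d\circ s$ is therefore homotopic to the stabilization map.
By Proposition \ref{prop:normal-form}, the same holds for $s\circ d$ after
further stabilization.

It follows that, in the colimit, $d$ is bijective on $\pi_0$.  It is injective
on $\pi_i$ because a sphere freely homotopic to a null-homotopic sphere is
null-homotopic.  To prove surjectivity, let $\gamma$ be a class based at $de$.
Transport $s\gamma$ along a path from $s(de)$ to $e$.  The image of the resulting
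class under $d$ is freely homotopic to $\gamma$.  It equals $\gamma$, because the
fundamental group of a simplicial group acts trivially on all its homotopy
groups.  Thus $d$ is a weak equivalence.

Finally, scaling the added variables shows that $\Fr^\infty(X)$ is weakly
equivalent to $GL(\cO(X\times\Delta^\bullet))$.  By definition, $\pi_i$ of this
simplicial group is the Karoubi--Villamayor group $KV_{i+1}(\cO(X))$.  If $R$
is a field, then $\cO(X)$ is regular noetherian, so
$KV_{i+1}(\cO(X))=K_{i+1}(X)$ for $i\geq0$ \cite[Section~IV.11]{Weibel2013}.
\end{proof}

\section{Tubular neighborhoods}

\begin{proof}[Proof of Theorem \ref{thm:tubular}]
Let $\cN_0$ be the total space of the normal bundle of $X$ in $\A^m_R$.  Since
$\cN_0$ is affine, its cotangent bundle is the pullback of the sum of
$\Omega_{X/R}$ and the conormal bundle.  It is thus free of rank $m$.
Corollary \ref{cor:existence} gives an \'etale morphism
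$e_1:\cN_1=\cN_0\times\A^k\to\A^{m+k}_R$.

We first correct the restriction to $X$.  Let $\pi:\cN_1\to X\subseteq\A^m_R$ be
the projection, and extend $e_1|_X$ to a polynomial map
$q:\A^m_R\to\A^{m+k}_R$.  On $\cN_2=\cN_1\times\A^m$ define
\[
 e_2(\xi,v)=\bigl(v+\pi(\xi),\ e_1(\xi)-q(v+\pi(\xi))\bigr).
\]
This differs from $e_1\times\id$ by automorphisms of the source and the target,
so it is \'etale.  On the zero section, $e_2(x)=(x,0)$.

The separated \'etale morphism $e_2^{-1}(X)\to X$ has a section, which is open
and closed.  Hence $e_2^{-1}(X)=X\sqcup D$ with $D$ closed in $\cN_2$.  Choose
$h\in\cO(\cN_2)$ equal to $0$ on $X$ and to $1$ on $D$.  On
$\cN=\cN_2\times\A^3$ define the \'etale morphism
\[
 e_3(\xi,t)=\bigl(e_2(\xi),\ \Phi(t)-(0,0,h(\xi))\bigr).
\]
A point of $e_3^{-1}(X)$ over $D$ would satisfy $\Phi(t)=(0,0,1)$, which
Proposition \ref{prop:Phi}(ii) excludes.  Over $X$ the equation is $\Phi(t)=0$,
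which defines $t=0$ by Proposition \ref{prop:Phi}(iii).  Thus $e_3^{-1}(X)$ is
the zero section.

The bundle $\cN$ is the normal bundle of $X$ in the target of $e_3$, and the
differential of $e_3$ induces an automorphism of this bundle.  Precomposing
$e_3$ with the inverse automorphism gives $e$.
\end{proof}

\begin{corollary}[\'Etale models]\label{cor:models}
Let $Y$ be a smooth quasi-projective variety over a field.  There are a vector
bundle torsor $Y'\to Y$ and a vector bundle $Y''\to Y'$ such that $Y''$ is
affine and \'etale over an affine space.
\end{corollary}

\begin{proof}
Jouanolou's lemma \cite{Jouanolou1973} provides a vector bundle torsor $Y'\to Y$
with $Y'$ affine.  Apply Theorem \ref{thm:tubular} to $Y'$.
\end{proof}

\begin{corollary}[Finite groups in Keller extensions]\label{cor:galois}
For every finite group $\Gamma$ there are a Keller map $F:\C^N\to\C^N$ and a
field $L$ with
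\[
 \C(F_1,\ldots,F_N)\subseteq L\subseteq\C(x_1,\ldots,x_N)
\]
such that $\C(x_1,\ldots,x_N)/L$ is Galois with group $\Gamma$.  For suitable
$\Gamma$, the field $L$ is not stably rational over $\C$.
\end{corollary}

\begin{proof}
Embed $\Gamma$ in $S_r$ with $r\geq2$.  Let $\widetilde Y=GL_r/\Gm^r$ be the
smooth affine variety of ordered decompositions of $\C^r$ into lines.  The group
$\Gamma$ acts freely by permuting the lines, so $Y=\widetilde Y/\Gamma$ is smooth
and affine.  Theorem \ref{thm:tubular} gives a vector bundle $\cN\to Y$ and an
\'etale morphism $\cN\to\A^N$.  Its pullback $\widetilde\cN$ to $\widetilde Y$ is
a connected Galois cover of $\cN$ with group $\Gamma$.

The big Bruhat cell gives an open subset $\A^{r^2-r}\subseteq\widetilde Y$, over
which $\widetilde\cN$ is trivial by the Quillen--Suslin theorem.  Hence
$\widetilde\cN$ contains an open copy of $\A^N$.  The composite
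\[
 \A^N\hookrightarrow\widetilde\cN\longrightarrow\cN\longrightarrow\A^N
\]
is \'etale, and rescaling one component makes it a Keller map.  Take
$L=\C(\cN)$.

The variety $\widetilde Y$ is an open subset of $(\PP^{r-1})^r$.  It is therefore
equivariantly birational to the faithful linear representation $(\C^{r-1})^r$,
and $L$ is purely transcendental over the invariant field of this
representation.  Saltman \cite{Saltman1984} constructed finite groups for which
the invariant fields of faithful complex representations are not stably
rational.
\end{proof}

\section{Transfer to flexible targets}

We now work over $\C$.  To apply Corollary \ref{cor:existence} with base $Y$, we
must extend $f:X\to Y$ to a smooth morphism $X\times\A^k\to Y$.

\begin{lemma}[Generic flows]\label{lem:generic-flow}
Let $Y$ be as in Theorem \ref{thm:flexible}.  Given finitely many nonzero
covectors $\xi_i\in T^*_{y_i}Y$, there is a $\Ga$-action on $Y$ whose vector
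field $\delta$ satisfies $\xi_i(\delta(y_i))\neq0$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $Y$ is homogeneous under a semisimple group.  Take a nilpotent
element of the Lie algebra with nonzero component in each simple ideal.  Its
adjoint orbit is irreducible and spans the Lie algebra.  Each of the required
conditions therefore defines a dense open subset of the orbit.

Suppose that $Y$ is affine and flexible.  We may assume $\dim Y\geq2$, since
otherwise $Y$ is a point or $\A^1$.  The group generated by the $\Ga$-actions is
transitive on $Y$, and the stabilizer of a point $y$ induces all of $SL(T_yY)$
\cite[Theorem~0.1 and Section~4]{AFKKZ2013}.  Fix a nontrivial $\Ga$-action.  For
each $i$, its conjugate by some element $\alpha_i$ of this group satisfies the
$i$th condition.  Concatenating words for the $\alpha_i$ places them all in one
family $\varphi_1(t_1)\cdots\varphi_s(t_s)$ of products of flows.  The parameter
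space $\A^s$ is irreducible, so conjugation by a general member of the family
satisfies every condition.
\end{proof}

\begin{lemma}[Avoiding a small closed set]\label{lem:avoid}
Let $X$ be an affine variety and let $\Sigma\subseteq X\times\A^r$ be a closed
set of dimension at most $\nu$, disjoint from $X\times\{0\}$.  If $r\geq2\nu+3$,
there is a smooth $X$-morphism
\[
 \psi:X\times\A^{r+\nu+1}\longrightarrow X\times\A^r
\]
that sends the zero section to the zero section and whose image misses $\Sigma$.
\end{lemma}

\begin{proof}
We use induction on $\nu$, beginning with $\nu=-1$ and $\Sigma=\emptyset$.  Give
$\Sigma$ its reduced structure and choose a smooth point of $\Sigma$ on each
irreducible component.  Consider the following subsets of the space $\PP^{r-1}$
of directions in $\A^r$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the directions of the points at infinity of the closure of $\Sigma$ in
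$X\times\PP^r$;
\item the directions $[v]$ with $(x,v)\in\Sigma$;
\item the directions $[v-v']$ with $(x,v),(x,v')\in\Sigma$ and $v\neq v'$;
\item the directions of the vectors $(0,v)$ tangent to $\Sigma$ at the chosen
points.
\end{enumerate}
Each has dimension at most $2\nu\leq r-3$, so a general line misses all their
closures.  Choose linear coordinates $\A^r=\A^{r-2}\times\A^2$ in which this line
corresponds to the second factor.  Let $\rho:\Sigma\to X\times\A^{r-2}$ be the
projection.  By (a), $\rho$ is proper and hence finite.  By (b), its image misses
the zero section.  By (c), it is injective.  By (d), the image $\Sigma_1$ of its
ramification locus is closed of dimension at most $\nu-1$.  Over the complement
of $\Sigma_1$, the morphism $\rho$ is finite, injective, and unramified, so it is
a closed immersion.

By induction there is a smooth $X$-morphism
$\psi_1:X'=X\times\A^{r+\nu-2}\to X\times\A^{r-2}$ that preserves zero sections
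and misses $\Sigma_1$.  The inverse image of $\Sigma$ in $X'\times\A^2$ is then
the graph of a morphism $\gamma:D\to\A^2$, where $D\subseteq X'$ is closed and
disjoint from the zero section.

The first two components of $\Phi$ define a smooth morphism $\phi:\A^3\to\A^2$;
we use instead the last two, $\phi=(b,c)$.  By Proposition \ref{prop:Phi}, this
$\phi$ is smooth, fixes the origin, and omits $(0,1)$.  Since $X'$ is affine,
there is a morphism $q:X'\to\A^2$ equal to $0$ on the zero section and to
$\gamma-(0,1)$ on $D$.  Put
\[
 \psi(x',t)=\bigl(\psi_1(x'),\ \phi(t)+q(x')\bigr).
\]
This morphism is smooth and preserves zero sections.  If $\psi(x',t)$ were in
$\Sigma$, then $x'\in D$ and $\phi(t)=(0,1)$, which is impossible.
\end{proof}

\begin{proposition}[Smooth extension]\label{prop:smooth}
For $f:X\to Y$ as in Theorem \ref{thm:flexible}, there is a smooth morphism
$F:X\times\A^k\to Y$, for some $k$, with $F(x,0)=f(x)$.
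\end{proposition}

\begin{proof}
We choose $\Ga$-actions $\varphi_1,\varphi_2,\ldots$ on $Y$, with vector fields
$\delta_i$, and put
\[
 f_i(x,t_1,\ldots,t_i)=\varphi_i(t_i)\cdots\varphi_1(t_1)f(x).
\]
In the bundle of lines of $f_i^*T^*Y$, let $I_i$ be the closed set of covectors
that annihilate $\partial f_i/\partial t_1,\ldots,\partial f_i/\partial t_i$.
Let $I_i^0$ be its part over $t=0$.  Thus $I_0=I_0^0$ has dimension at most
$\nu=\dim X+\dim Y-1$.

Each $\varphi_i(t_i)$ is an automorphism of $Y$ that preserves $\delta_i$.
Pulling covectors back by it gives isomorphisms
\[
 I_i\simeq\{[\xi]\in I_{i-1}:\xi(\delta_i)=0\}\times\A^1,
 \qquad
 I_i^0\simeq\{[\xi]\in I_{i-1}^0:\xi(\delta_i)=0\}.
\]
By Lemma \ref{lem:generic-flow}, we can choose $\delta_i$ so that
$\xi(\delta_i)$ vanishes identically on no irreducible component of $I_{i-1}$ or
of $I_{i-1}^0$.  By induction, $\dim I_i\leq\nu$ for all $i$, and $I_i^0$ is
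empty for $i>\nu$.

Take $r=2\nu+3$, and let $\Sigma$ be the image of $I_r$ in $X\times\A^r$.  It is
closed, has dimension at most $\nu$, and misses the zero section.  The morphism
$f_r$ is smooth outside $\Sigma$.  With $\psi$ as in Lemma \ref{lem:avoid}, set
$F=f_r\circ\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}]
If (i) holds, the differential along $X\times\{0\}$ gives (ii).  Assume (ii), and
let $F:X'=X\times\A^k\to Y$ be the smooth morphism of Proposition
\ref{prop:smooth}.  In $K_0(X')$,
\[
 [\Omega_{X'/Y}]=[\Omega_{X'}]-[F^*\Omega_Y].
\]
Restriction to $X\times\{0\}$ is an isomorphism on $K_0$, because $X$ is regular.
By (ii), the restricted class is an integer.  Since $X'$ is affine,
$\Omega_{X'/Y}$ is stably free.  Corollary \ref{cor:existence}, applied with
$S=Y$, gives (i).
\end{proof}

\section{Compact connected Lie groups}

We begin with the stable statement.

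\begin{corollary}[Stable \'etale coordinates on groups]\label{cor:stable-groups}
Let $G$ be a compact connected Lie group of dimension $n$.  For all large $k$
there is an \'etale morphism $G_\C\times\A^k\to\A^{n+k}$.  There is an \'etale
morphism $\A^{n+k}\to G_\C\times\A^k$ for some $k$ if and only if $G$ is
semisimple.
\end{corollary}

\begin{proof}
The cotangent bundle of $G_\C$ is trivial, so Theorem \ref{thm:classification}
gives the first morphism.  If $G$ is semisimple, Theorem \ref{thm:flexible}
with $X$ a point gives the second.  Otherwise $G_\C$ has a nontrivial character,
and this nonconstant unit prevents domination by an affine space.
\end{proof}

Theorem \ref{thm:groups} allows no added variables, and rank one requires a
separate construction.

\begin{proposition}[Rank one]\label{prop:rank-one}
The variety $SL_2(\C)$ has a nonfinite \'etale endomorphism $F$ with
$F(-\sigma)=-F(\sigma)$.
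\end{proposition}

\begin{proof}
With $B,E$ as in \eqref{eq:BE}, consider the polynomials
\[
 B^\circ=B(g^2h,g)=1+2g^2h-3g^5h^2,
 \qquad
 E^\circ=E(g^2h,g)=1+g^2h-2g^5h^2.
\]
Both vanish at $(g,h)=(1,1)$, where their differentials $-11\,dg-4\,dh$ and
$-8\,dg-3\,dh$ are independent.  Hence there is a polynomial automorphism
$(g,h)=\alpha(p,q)$ of the plane with $\alpha(0,0)=(1,1)$ and
\begin{equation}\label{eq:alpha}
 B^\circ\circ\alpha\equiv p\pmod{(p^2,q)},
 \qquad
 E^\circ\circ\alpha\equiv q\pmod{(p^4,pq,q^2)}.
\end{equation}
Indeed, an affine substitution makes the linear parts equal to $p$ and $q$.  A
substitution $q\mapsto q+\lambda_2p^2+\lambda_3p^3$ then removes the terms $p^2$
and $p^3$ from $E^\circ$.

Write the source as $uv-xs=1$, and put
\[
 (g,h)=\alpha(xu,x^3v),
 \qquad
 \kappa=x^4+gh,
 \qquad
 \beta=g\kappa,
\]
\[
 a=\frac{\kappa E(\beta,g)}{x^3},
 \qquad
 b=\frac{B(\beta,g)}{x},
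 \qquad
 c=xg.
\]
We have $g\equiv h\equiv\kappa\equiv1\pmod x$ and $\beta\equiv g^2h\pmod{x^4}$.
By \eqref{eq:alpha}, $a$ and $b$ are polynomials, with $a\equiv v$ and
$b\equiv u$ modulo $x$.  Thus $x$ divides $ab-1$ in $\cO(SL_2)$.  Modulo $g$, the
element $x$ is invertible and $\beta=0$, so $a=x$ and $b=1/x$.  Thus $g$ also
divides $ab-1$.  The ideals $(x)$ and $(g)$ are comaximal, so $t=(ab-1)/c$ is
regular.  We obtain a morphism $F=(a,b,c,t)$ to the variety $ab-ct=1$.  Under
$\sigma\mapsto-\sigma$, the functions $g,h,\kappa,\beta$ are even, so $a,b,c,t$
are odd.

By Lemma \ref{lem:root}, $ca=a_H$ and $b=b_H$ for $H=cT^3+T^2$.  Also
$d\beta\equiv g^2\,dh$ modulo $dx,dg$.  Therefore
\[
 \frac{da\wedge db\wedge dc}{c}
 =\frac{dx\wedge d\beta\wedge dg}{x^3c^2}
 =\frac{dx\wedge dh\wedge dg}{x^5}
 =\lambda\,\frac{du\wedge dv\wedge dx}{x}
\]
for a constant $\lambda\neq0$.  The first and last forms are the standard
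nowhere vanishing volume forms of the target and the source, so $F$ is \'etale.

If $F$ were finite, it would be an automorphism, since $SL_2(\C)$ is simply
connected.  But the connected divisor $c=0$ of the target pulls back to the
disjoint union of $x=0$ and $g=0$.  Both are nonempty, because $SL_2(\C)$ has no
nonconstant units.  Hence $F$ is not finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
It remains to compare (i) and (iii).  An endomorphism of the variety $\Gm^n$ is a
homomorphism followed by a translation.  If it is \'etale, the homomorphism is an
isogeny, so the endomorphism is finite.

Suppose that $G$ is not a torus.  As a variety, $G_\C$ is the product of its
derived group and an algebraic torus.  We may thus assume that $G_\C$ is
semisimple and nontrivial.  In rank one it is $SL_2(\C)$ or $PGL_2(\C)$.  The map
of Proposition \ref{prop:rank-one} descends to the latter group, where it remains
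\'etale and nonfinite.

In higher rank, the big Bruhat cell is isomorphic to $\mathbb T\times\A^q$, where
$\mathbb T$ is a maximal torus and $q\geq4$ is the number of roots.  It is the
nonvanishing locus of the highest-weight matrix coefficient $h$ of a
representation with regular highest weight.  On the cell, $h$ depends only on the
factor $\mathbb T$, and so does the density of the invariant volume form.

Let $\Psi$ be the map $\Phi\times\id$ of $\A^q$, composed with the inverse of its
linear part at the origin.  It is a nonsurjective Keller map with
$\Psi(v)=v+O(|v|^2)$.  For an integer $k\geq1$, define on the cell
\[
 F(\tau,v)=\bigl(\tau,\ \varepsilon^{-1}\Psi(\varepsilon v)\bigr),
 \qquad
 \varepsilon=h(\tau)^k.
\]
For $f\in\cO(G_\C)$, Taylor expansion gives $F^*f=f+\varepsilon P_f(\varepsilon)$.
Here $P_f$ is a polynomial with coefficients in $\cO(G_\C)[h^{-1}]$ that does not
depend on $k$.  For large $k$, the function $F^*f$ is therefore regular for every
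$f$ in a finite generating set.  Thus $F$ extends to an endomorphism of $G_\C$.
It preserves the invariant volume form, so it is \'etale.  Since $F^*h=h$, the
complement of the cell maps to itself, and so $F$ is not surjective.  A finite
dominant morphism is surjective.  Hence $F$ is not finite.
\end{proof}

\section{Further remarks}

\begin{remark}[Stabilization is necessary]\label{rem:haar}
If $G$ is semisimple of dimension $n>0$, there is no \'etale morphism
$(f_1,\ldots,f_n):G_\C\to\A^n$.  Its Jacobian with respect to the invariant
volume form would be a unit of $\cR(G)$, hence a nonzero constant.  By Stokes'
theorem, however, $\int_Gdf_1\wedge\cdots\wedge df_n=0$.  Corollary
\ref{cor:stable-groups} shows that this Haar obstruction disappears when
variables are added.
\end{remark}

\begin{remark}[Relation to the Jacobian conjecture]\label{rem:quadric}
Theorem \ref{thm:classification} contradicts the Jacobian conjecture already for
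the quadric $Q=\{xy=z^2-1\}$.  Its cotangent bundle is stably free, and the
complement of the line $x=0$, $z=1$ is isomorphic to $\A^2$.  An \'etale morphism
$Q\times\A^k\to\A^{k+2}$ thus restricts to an \'etale endomorphism of $\A^{k+2}$.
If the restriction were invertible, the original morphism would be birational and
\'etale, hence injective.  This is impossible, because a proper subset of its
source would already map onto the target.
\end{remark}

\begin{remark}[The number of variables]
A smooth complex affine $n$-fold embeds in $\A^{2n+1}$.  If its cotangent bundle
is trivial, the proof of Corollary \ref{cor:existence} permits $m=3n+1$ and gives
a target of dimension $(n+3)(3n+8)$.  We do not know whether the number of added
variables can be bounded independently of $n$.
\end{remark}

\begin{remark}[Scope]
Apart from Theorem \ref{thm:groups}, the main results are stable statements.
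None of them bears on the Jacobian conjecture in the plane.  Corollary
\ref{cor:galois} does not determine which groups occur as the full monodromy
group of a Keller map.
\end{remark}

\end{document}
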